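\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\md}{\mathrm d}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\crit}{\mathrm{crit}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{On the lifespan for semilinear Tricomi equations with critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $\partial_t^2u-t^m\Delta u=|u|^p$ with initial data $\ve(f,g)$, where $m\ge0$, $n\ge2$, $f,g\in C_0^\infty(\R^n)$, and $p$ is the critical exponent. For nonnegative data, blowup and the bound $T_\ve\le\exp(C\ve^{-p(p-1)})$ on the lifespan are known. We first prove that every nonzero pair of data, of any sign and size, leads to blowup. We then prove that $\ve^{p(p-1)}\log T_\ve$ has a positive finite limit as $\ve\to0$. The limit is $2/(m+2)$ times the blowup time of an explicit nonlocal equation on the sphere, whose initial value comes from the radiation field of $(f,g)$. For $m=0$ this includes the sharp lower bound of the lifespan for the critical wave equation in all dimensions, without radial symmetry.
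\end{abstract}

\section{Introduction}

This paper deals with the lifespan of solutions to the semilinear generalized Tricomi equation
\begin{equation}\label{main}
\left\{\begin{aligned}
&\partial_t^2u-t^m\Delta u=|u|^p,\\
&u(0,\cdot)=\ve f,\quad \partial_tu(0,\cdot)=\ve g.
\end{aligned}\right.
\end{equation}
Here $t\ge0$, $x\in\R^n$, $n\ge2$, $m\ge0$ is real, $\ve>0$, and $f,g\in C_0^\infty$ are real and supported in $\{|x|<M\}$, $M\ge1$. Throughout,
\[
\mu=\frac m{m+2},\qquad d=\frac{n-1}2,\qquad k=d+\frac\mu2,\qquad \tau=\phi(t)=\frac2{m+2}t^{\frac{m+2}2}.
\]
The critical exponent $p_\crit(m,n)>1$ is the positive root of
\begin{equation}\label{crit}
kp^2-(k+1-2\mu)p-1=0.
\end{equation}
For $m=1$ this equation is $(3n-2)p^2-3np-6=0$, and for $m=0$ it defines the Strauss exponent.

He, Witt and Yin \cite{HWY1,HWY2,HWY3} identified $p_\crit$ as the threshold between blowup and small data global existence. In \cite[Theorem 1.1]{HWY3} they proved blowup at $p=p_\crit$ for $m=1$ and nonnegative data. Lin and Tu \cite{LT} extended this to all $m>0$ and obtained $T_\ve\le\exp(C\ve^{-p(p-1)})$, again for nonnegative data. We remove the sign condition, prove the matching lower bound, and determine the constant in the exponent.

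By a solution on $[0,T)$ we mean a weak solution in $L^\infty_{\rm loc}([0,T);L^{p+1}(\R^n))$. For $p=p_\crit$ there is a unique maximal solution, and $T_\ve$ denotes its lifespan. This is also the lifespan in the energy class (see Remark \ref{energy}).

\begin{theorem}\label{thm1}
Let $n\ge2$, $m\ge0$, $p=p_\crit(m,n)$ and $(f,g)\ne(0,0)$. Then $T_\ve<\infty$ for every $\ve>0$.
\end{theorem}

The second theorem needs some notation. Let $\chi_+^a(z)=z_+^a/\Gamma(a+1)$, continued analytically to all $a\in\mathbb C$. The radiation field of $(f,g)$ is the function on $\R\times\Sp$ given by
\begin{equation}\label{rad}
\cF(z,\omega)=2^{-k}\int_{\R^n}\Big(2^{\mu-1}c_1\chi_+^{\mu-1-k}(z+\omega\cdot y)f(y)+c_2\chi_+^{-k}(z+\omega\cdot y)g(y)\Big)\md y,
\end{equation}
where $c_1=\pi^{-n/2}\Gamma(\frac{1+\mu}2)$ and $c_2=\pi^{-n/2}(1-\mu)^{\mu-1}\Gamma(\frac{3-\mu}2)$. With $p'=p/(p-1)$ and the hypergeometric function $R(z)={}_2F_1(\frac\mu2,1-\frac\mu2;1;-z)$, put
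\begin{equation}\label{K}
\begin{gathered}
K(a)=\frac{(1-\mu)^{2\mu}\,\Gamma(d+1/p')}{2(2\pi)^d\,\Gamma(1/p')}\int_0^\infty\frac{R(z/2)\,\md z}{(z+a)^{d+1/p'}},\\
\cK A(\omega)=\int_{\Sp}K(1-\omega\cdot\omega')A(\omega')\,\md\omega'.
\end{gathered}
\end{equation}
Let $[0,\sigma_*)$ be the maximal interval of existence, in $C(\Sp)$, of the solution $A(\sigma,\omega)$ to
\begin{equation}\label{ode}
\partial_\sigma A=(\cK A)^p,\qquad A(0,\omega)=A_0(\omega):=\int_\R|\cF(z,\omega)|^p\,\md z.
\end{equation}

\begin{theorem}\label{thm2}
Let $n\ge2$, $m\ge0$, $p=p_\crit(m,n)$ and $(f,g)\ne(0,0)$. Then $0<\sigma_*<\infty$ and
\[
\lim_{\ve\to0}\ve^{p(p-1)}\log T_\ve=\frac{2\sigma_*}{m+2}.
\]
\end{theorem}

\begin{remark}\label{explicit}
Let $\Lambda$ be the constant $\cK1$, and let $\bar A_0$ be the mean of $A_0$. Since $K>0$, comparison and Jensen's inequality give
\[
(\max A_0)^{1-p}\le(p-1)\Lambda^p\sigma_*\le\bar A_0^{\,1-p}.
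\]
For radial data $A_0$ is constant, so the limit in Theorem \ref{thm2} is $2/\big((m+2)(p-1)\Lambda^pA_0^{p-1}\big)$.
\end{remark}

\begin{remark}
For $m=0$, the lower bound $T_\ve\ge\exp(c\ve^{-p(p-1)})$ is due to Zhou \cite{Z3,Z2} for $n=2,3$, and to Lindblad and Sogge \cite{LS} for $n\le8$ or radial data. Tataru \cite{Tat} proved a weaker lower bound in all dimensions. The case $n\ge9$ is listed as open in \cite{WY}, and we know of no later solution. Theorem \ref{thm2} settles it. Upper bounds of the same order for $n\ge4$, under sign conditions, are in \cite{TW,ZH}.
\end{remark}

The fundamental solution of the Tricomi operator in the hyperbolic region was computed by Yagdjian \cite{Y1,Y2}. Critical blowup for related operators with damping and mass has been studied recently in \cite{LPT,MNS}; these papers give upper bounds of the lifespan. For $m>0$ we are not aware of an earlier sharp lower bound at $p=p_\crit$. Exact lifespan asymptotics go back to John and H\"ormander for quasilinear wave equations (see \cite[Chapter VI]{Hor}), where the radiation field also determines the limit, and to Lindblad \cite{Lin} for the subcritical equation $\Box u=u^2$ with $n=2,3$.

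Let us describe the proofs. For Theorem \ref{thm1} we recast the Radon transform argument of Yordanov and Zhang \cite{YZ}, which was adapted to the Tricomi operator in \cite{HWY3}, as a quantitative criterion without sign conditions. An analytic continuation then shows that a global solution has compact support in space-time. John \cite{John} reached the same conclusion for the subcritical wave equation with $n=3$.

For Theorem \ref{thm2} the main tool is an $L^{q/p}$--$L^q$ estimate between dyadic regions of the light cone, which has no loss when the source concentrates at the boundary of the cone. It is related to the weighted Strichartz estimates of \cite{GLS,Tat,HWY2}, and the use of hyperbolic space comes from \cite{Tat}. With this estimate we show that \eqref{ode} governs the solution in the slow time $\sigma=\ve^{p(p-1)}\log\tau$. A Harnack inequality for \eqref{ode}, proved by reflection as in Ye's work on the Yamabe flow \cite{Ye}, lets us apply the blowup criterion just before $\sigma_*$.

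Section 2 contains the proof of Theorem \ref{thm1}. The linear estimates are proved in Section 3, and Theorem \ref{thm2} in Section 4. From now on $p=p_\crit(m,n)$, $q_0=p+1$ and $\ell=k-1/p$. Equation \eqref{crit} gives
\begin{equation}\label{ids}
\ell=n-\mu-kp,\qquad (p+1)\ell=n-1-\mu,\qquad (n-\ell)(p-1)=(1-\mu)(p+1).
\end{equation}
In particular $0<\ell<d$ and $kp>1$. We write $\tau'=\phi(t')$ and often use $\md t=(1-\mu)^\mu\tau^{-\mu}\md\tau$. Constants may depend on $m,n,M,f,g$, but not on $\ve$.

\section{Proof of Theorem \ref{thm1}}

We first recall the linear theory. By \cite[Theorem 3.1]{Y1} and \cite[Lemma 2.1]{Y2}, or by d'Alembert's formula if $m=0$, the solution of the one-dimensional equation $\partial_t^2w-t^m\partial_\rho^2w=F$ with data $(w_0,w_1)$ is
\begin{equation}\label{1d}
\begin{split}
w(t)={}&\pi^dc_1\tau^{1-\mu}\chi_+^{\mu/2-1}(\tau^2-\rho^2)*w_0+\pi^dc_2\chi_+^{-\mu/2}(\tau^2-\rho^2)*w_1\\
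&+\int_0^tE(t,t',\cdot)*F(t')\,\md t',
\end{split}
\end{equation}
where
\[
E(t,t',\rho)=\frac{(1-\mu)^\mu}{2(\tau\tau')^{\mu/2}}\,R\Big(\frac{(\tau-\tau')^2-\rho^2}{4\tau\tau'}\Big)1_{|\rho|<\tau-\tau'}.
\]
Pfaff's transformation reads $R(z)=(1+z)^{-\mu/2}{}_2F_1(\frac\mu2,\frac\mu2;1;\frac z{1+z})$. The last series has nonnegative coefficients and converges at $1$. Thus, for $z>0$,
\begin{equation}\label{Rprop}
R(z)\sim(1+z)^{-\mu/2},\qquad z^{\mu/2}R(z)\ \text{is nondecreasing}.
\end{equation}

In $\R^n$, let $u_0$ be the free solution with data $(f,g)$. Let $W(t,t')\varphi$ be the free solution with data $(0,\varphi)$ at time $t'$, and put $\cW F(t)=\int_0^tW(t,t')F(t')\,\md t'$. Then \eqref{main} is equivalent to $u=\ve u_0+\cW|u|^p$. The following linear estimate is proved in Section 3.

\begin{lemma}\label{fixed}
There are $q_1>q_0$ and $0\le\theta<2/q_0$ such that, for $q_0\le q\le q_1$ and $0<t'<t\le t_0$,
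\[
\|W(t,t')\varphi\|_{L^q}\le C(t_0)(t-t')^{-\theta}\|\varphi\|_{L^{q/p}}.
\]
\end{lemma}

For each such $q$, Picard iteration gives a unique maximal solution in $L^\infty_{\rm loc}([0,T^{(q)});L^q)$. It is supported in $|x|\le\tau+M$, so $T^{(q)}\le T^{(q_0)}=T_\ve$. Moreover,
\begin{equation}\label{cont}
T^{(q)}<\infty\quad\Longrightarrow\quad u\notin L^q([0,T^{(q)})\times\R^n).
\end{equation}
Otherwise, since $\theta+(p-1)/q<1$, the integral $\int_{t_1}^t(t-t')^{-\theta}\|u(t')\|_{L^q}^{p-1}\md t'$ would be uniformly small for $t_1$ near $T^{(q)}$. Then $\|u(t)\|_{L^q}$ would stay bounded and $u$ could be continued.

\begin{remark}\label{energy}
By \eqref{ids}, $\frac{n(p-1)}{2(p+1)}<1-\mu$. Hence $H^1\subset L^{q_0}$ and $W^{1,q_0/p}\subset H^\mu$. The first inclusion shows that energy solutions belong to our class. Conversely, Lemma \ref{fixed} and Gronwall's inequality, applied to difference quotients, give $\nabla u\in L^\infty_{\rm loc}([0,T_\ve);L^{q_0})$. So $|u|^p\in L^\infty_{\rm loc}([0,T_\ve);H^\mu)$. Solutions of $y''+t^my=0$ satisfy $|y|+\langle t\rangle^{-m/2}|y'|\le C$. By scaling, the symbols of $W$ and $\partial_tW$ are therefore $O(\langle\xi\rangle^{\mu-1})$ and $O(\langle\xi\rangle^\mu)$ on bounded time intervals. It follows that $u\in C([0,T_\ve);H^1)\cap C^1([0,T_\ve);L^2)$.
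\end{remark}

Both theorems rely on the next criterion. For $\rho<\phi(T_\ve)$ let
\[
I(\rho)=\iint_{\phi(t)<\rho}|u|^p\,\md x\,\md t.
\]

\begin{lemma}\label{criterion}
There is a constant $C_0$ such that, if $0<\ve\le1$, $M\le\rho_0<\rho_1<\phi(T_\ve)$ and $I(\rho_0)\ge C_0\ve$, then
\[
\log\phi(T_\ve)\le\log\rho_1+C_0+C_0H(\rho_1)^{1-p},\qquad H(\rho):=\int_{\rho_0}^{\rho}\big(z^{-\ell}I(z)\big)^p\,\frac{\md z}z.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1. The upper bound of $I$.}
Let $\rho=\phi(t_0)\ge M$ with $2t_0<T_\ve$. Choose a smooth $\eta\ge0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Multiply $(\int u\,\md x)''=\int|u|^p\md x$ by $\eta(t/t_0)^{2p'}$, integrate by parts, and use Young's inequality. By \eqref{ids} this gives
\begin{equation}\label{Iup}
I(\rho)\le C+Ct_0^{1-2p'}\rho^n\le C\rho^\ell,\qquad M\le\rho<\phi(T_\ve/2).
\end{equation}

\textbf{Step 2. The lower bound of $I$.}
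Let $\bar u$ be the spherical mean of $u$. Its Radon transform is
\[
\mathbf Ru(t,\rho)=c_n\int_{|\rho|}^{\tau+M}\bar u(t,r)(r^2-\rho^2)^{d-1}r\,\md r.
\]
It solves the one-dimensional equation with source $\mathbf R(|u|^p)\ge0$. Take $\rho=\tau-z$ with $4\rho_0\le z\le\tau/2$. The first two terms in \eqref{1d} are then $O(\ve(\tau z)^{-\mu/2})$. If $\tau'\le z/4$ and $|\rho'|\le\tau'+M$, then $|\rho-\rho'|<\tau-\tau'$, and \eqref{Rprop} gives $E(t,t',\rho-\rho')\ge c(\tau z)^{-\mu/2}$. Since $E\ge0$ everywhere, for $C_0$ large we get
\begin{equation}\label{radlow}
\mathbf Ru(t,\tau-z)\ge c(\tau z)^{-\mu/2}I(z/4).
\end{equation}
On the other hand, a change of variable gives
\[
(\tau z)^{-d}|\mathbf Ru(t,\tau-z)|\le C\int_0^1\big|\bar u\big(t,\tau+M-\vartheta(z+M)\big)\big|(1-\vartheta)^{d-1}\md\vartheta.
\]
As $\vartheta^{-1/p}(1-\vartheta)^{d-1}$ is integrable, Minkowski's inequality bounds the $L^p(\md z)$ norm of the right side by $C\tau^{-2d/p}\|u(t)\|_{L^p}$. Together with \eqref{radlow} and $kp=\ell p+1$, this yields
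\[
\|u(t)\|_{L^p}^p\ge c\tau^{2d-kp}H(\tau/8),\qquad \tau\ge8\rho_0.
\]
Integrating over $\rho/2<\tau<\rho$ and using \eqref{ids}, we obtain
\begin{equation}\label{Ilow}
\rho^{-\ell}I(\rho)\ge cH(\rho/16),\qquad 16\rho_0\le\rho<\phi(T_\ve).
\end{equation}

\textbf{Step 3. Iteration.}
By \eqref{Ilow}, $\rho H'(\rho)\ge cH(\rho/16)^p$. So, once $H\ge y$, an increase of $\log\rho$ by $\log16+Cy^{1-p}$ gives $H\ge2y$, as long as the solution exists. By \eqref{Iup} and \eqref{Ilow}, $H(\rho)\le C$ for $\rho<\phi(T_\ve/2)/16$. Starting from $y=H(\rho_1)$, this bound is exceeded after $O(1+\log^+(1/y))$ doublings. In total they increase $\log\rho$ by $O(1+y^{1-p})$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Absorb $\ve$ into the data and suppose that $u$ is global. By Lemma \ref{criterion}, $I$ is bounded, so $|u|^p\in L^1(\R_+\times\R^n)$.

Let $\nu=(1-\mu)/2$ and let $\mathsf K_\nu$ be the modified Bessel function. For $\operatorname{Re}\lambda\ge0$, $\lambda\ne0$, put
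\[
\Phi_\lambda(x)=\int_{\Sp}e^{\lambda x\cdot\omega}\md\omega,\qquad
\psi_\lambda(t)=\frac2{\Gamma(\nu)}\Big(\frac{\lambda\tau}2\Big)^\nu\mathsf K_\nu(\lambda\tau).
\]
These test functions are used in \cite{YZ,HWY1} with $\lambda=1$. We have $\psi_\lambda''=\lambda^2t^m\psi_\lambda$, $\psi_\lambda(0)=1$, and $\psi_\lambda'(0)=-c_3\lambda^{1-\mu}$ with $c_3>0$. Also $|\psi_\lambda|\le Ce^{-\tau\operatorname{Re}\lambda}$. Therefore
\[
L(\lambda)=\int(g+c_3\lambda^{1-\mu}f)\Phi_\lambda\,\md x+\iint|u|^p\psi_\lambda\Phi_\lambda\,\md x\,\md t
\]
is continuous for these $\lambda$ and holomorphic for $\operatorname{Re}\lambda>0$.

Fix $\lambda>0$ and let $y(t)=\int u\Phi_\lambda\,\md x$. By the equation, $\psi_\lambda^2(y/\psi_\lambda)'\to L(\lambda)$ as $t\to\infty$. For large $t$ we have $\psi_\lambda\sim\tau^{-\mu/2}e^{-\lambda\tau}$. So $L(\lambda)\ne0$ would imply $|y|\ge c\tau^{-\mu/2}e^{\lambda\tau}$ for large $t$. Since $\Phi_\lambda\le C\langle x\rangle^{-d}e^{\lambda|x|}$, H\"older's inequality on $|x|\le\tau+M$ gives $|y|\le C\tau^{2d/p'-d}e^{\lambda\tau}\|u(t)\|_{L^p}$. We would get $\|u(t)\|_{L^p}^p\ge c\tau^{2d-kp}$ and $I(\rho)\ge c\rho^\ell$ for large $\rho$, which is impossible. Hence $L$ vanishes on $(0,\infty)$, and so identically.

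Now let $\xi>0$. Then $\Phi_{i\xi}=\Phi_{-i\xi}$, but $(i\xi)^{1-\mu}\ne(-i\xi)^{1-\mu}$. So a linear combination of $\psi_{i\xi}$ and $\psi_{-i\xi}$ has initial values $(1,0)$. By \eqref{1d} it equals $\int e^{i\xi\tau z}\md\varpi(z)$, where $\varpi$ is the probability measure $\pi^dc_1\chi_+^{\mu/2-1}(1-z^2)$. The same combination of $L(\pm i\xi)=0$ reads
\[
\int e^{i\xi(\tau z+x\cdot\omega)}|u|^p\,\md\varpi(z)\,\md\omega\,\md x\,\md t=-\int e^{i\xi x\cdot\omega}g\,\md\omega\,\md x.
\]
Both sides are even and continuous in $\xi$, so this holds for all real $\xi$. Consequently the image of the positive measure $|u|^p\md\varpi\,\md\omega\,\md x\,\md t$ under the map $\tau z+x\cdot\omega$ is supported in $[-M,M]$. Since $1\in\operatorname{supp}\varpi$, it follows that $u=0$ for $\tau+|x|>M$.

Thus $u$ vanishes after some time $t_0$. Solving backwards gives $u(t)=\int_t^{t_0}W(t',t)|u(t')|^p\,\md t'$. By Lemma \ref{fixed} and Gronwall's inequality, $u\equiv0$. Then $f=g=0$, a contradiction.
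\end{proof}

\section{Strichartz estimates on dyadic regions of the light cone}

We shall use the Plancherel theorem on $\mathbb H^n=\{\xi=(\xi_0,\xi'):\xi_0=\sqrt{1+|\xi'|^2}\}$, see \cite[Chapter III, Theorem 1.5]{Hel}, in the following dual form.

\begin{lemma}\label{helg}
Let $[\xi,\omega]=\xi_0-\xi'\cdot\omega$. Then
\[
\Big\|\int_\R\int_{\Sp}[\xi,\omega]^{-d+i\lambda}\varphi(\lambda,\omega)\,\md\omega\,\md\lambda\Big\|_{L^2(\mathbb H^n)}\le C\Big\|\frac{\Gamma(i\lambda)}{\Gamma(d+i\lambda)}\varphi\Big\|_{L^2(\R\times\Sp)}.
\]
\end{lemma}

Our first task is to write $\cW$ as a superposition of Lorentz invariant kernels. Put $Q=(\tau-\tau')^2-|x-y|^2$.

\begin{lemma}\label{kernel}
There is a complex measure $\fm$, carried by at most two vertical lines in $\mathbb C$, such that $\int e^{2|\operatorname{Im}\zeta|}\md|\fm|<\infty$ and $R(z)=\int\chi_+^{d-\zeta}(z)\,\md\fm(\zeta)$ for $z>0$. On its support, $\kappa=\operatorname{Re}\zeta$ satisfies
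\begin{equation}\label{kappa}
\kappa\ge k,\qquad (\kappa-1/p)q_0\le n-1,\qquad \kappa q_0<n+1-\mu.
\end{equation}
With $c_0=\frac12(1-\mu)^\mu(4\pi)^{-d}$, the kernel of $W(t,t')$ is
\begin{equation}\label{Wker}
c_0(\tau\tau')^{-k}\int\chi_+^{-\zeta}\Big(\frac Q{4\tau\tau'}\Big)\md\fm(\zeta)=c_0\int4^\zeta(\tau\tau')^{\zeta-k}\chi_+^{-\zeta}(Q)\,\md\fm(\zeta).
\end{equation}
Moreover,
\begin{equation}\label{u0}
u_0(t)=c_1\tau^{1-\mu}\chi_+^{\mu-1-k}(\tau^2-|x|^2)*f+c_2\chi_+^{-k}(\tau^2-|x|^2)*g.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ids}, $(k-1/p)q_0=n-1-\mu$ and $kq_0=n-\mu+1/p$. So \eqref{kappa} holds for $\kappa=k$ and, if $m>0$, for slightly larger $\kappa$. For $m=0$ take the unit mass at $\zeta=d$. For $m>0$ let $\gamma=\mu/2$. Barnes' integral \cite[Section 2.1.3]{Erd} is
\[
R(z)=\frac1{2\pi i}\int_{\operatorname{Re}w=-\gamma/2}\frac{\Gamma(\gamma+w)\Gamma(1-\gamma+w)\Gamma(-w)}{\Gamma(\gamma)\Gamma(1-\gamma)}\chi_+^w(z)\,\md w.
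\]
Move the line just past the simple pole $w=-\gamma$ and put $\zeta=d-w$. The residue gives a point mass at $\zeta=k$. On the new line the density decays like $e^{-3\pi|\operatorname{Im}\zeta|/2}$, up to a power.

A radial distribution with compact support is determined by its Radon transform, and $\int_{\R^{n-1}}\chi_+^w(a-|x'|^2)\,\md x'=\pi^d\chi_+^{w+d}(a)$. So \eqref{Wker} and \eqref{u0} follow from \eqref{1d}.
\end{proof}

In estimates for a fixed $\zeta\in\operatorname{supp}\fm$, the implied constants are $O(e^{2|\operatorname{Im}\zeta|})$ by Stirling's formula. These estimates can therefore be integrated against $|\fm|$. Note that $d\le\kappa<d+1$. We fix $q_1>q_0$ with $\kappa q_1<n+1$ on $\operatorname{supp}\fm$.

Take an even $\beta_0\in C_0^\infty(-1,1)$ with integral $1$, and put $\beta_j(z)=2^j\beta_0(2^jz)-2^{j-1}\beta_0(2^{j-1}z)$ for $j\ge1$. Then $\sum_{j\ge0}\beta_j$ is the Dirac mass, and
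\begin{equation}\label{beta}
|\hat\beta_j(\lambda)|+|\lambda\hat\beta_j'(\lambda)|\lesssim\min(2^{-j}|\lambda|,2^j/|\lambda|)^2,\qquad j\ge1.
\end{equation}
The function $\Theta_j=\chi_+^{-\zeta}*\beta_j$ is supported in $[-1,\infty)$ and has Fourier transform $(i\lambda)^{\zeta-1}\hat\beta_j$. Hence it is Lipschitz, and $|\Theta_j|\lesssim2^{j\kappa}$.

\begin{lemma}\label{piece}
For $j\ge1$ and $\varrho,P>0$, convolution with $\Theta_j((\varrho^2-|x|^2)/P)$ maps $L^{q_0/p}(\R^n)$ to $L^{q_0}(\R^n)$ with norm $\lesssim2^{j(\kappa-(n+1)/q_0)}(P^{n+1}\varrho^{-2})^{1/q_0}$.
\end{lemma}

\begin{proof}
The Fourier multiplier is
\[
\frac1{2\pi}\int\hat\Theta_j(\lambda)\Big(\frac{\pi P}{i\lambda}\Big)^{n/2}e^{i\psi(\lambda)}\md\lambda,\qquad\psi(\lambda)=\frac{\lambda\varrho^2}P+\frac{P|\xi|^2}{4\lambda}.
\]
On each half-line $\psi'$ is monotone, and $\psi'+\lambda\psi''/2=\varrho^2/P$. So each interval $2^l\le\pm\lambda\le2^{l+1}$ splits into one on which $\psi'\ge\varrho^2/(2P)$ and one on which $|\psi''|\gtrsim2^{-l}\varrho^2/P$. By van der Corput's lemma, the integral of $e^{i\psi}$ over any subinterval is $O((2^lP)^{1/2}/\varrho)$. Using \eqref{beta}, we bound the multiplier by
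\[
\sum_{l\in\mathbb Z}4^{-|l-j|}2^{l(\kappa-d-1)}P^{d+1}\varrho^{-1}\lesssim2^{j(\kappa-d-1)}P^{d+1}\varrho^{-1}.
\]
Since $q_0/p=q_0'$, it remains to interpolate this $L^2$ bound with the $L^1\to L^\infty$ bound $2^{j\kappa}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fixed}]
Write $\chi_+^{-\zeta}(1-|x|^2)=\sum_j\Theta_j(1-|x|^2)$. The terms are supported in $|x|\le2$. So convolution with the $j$-th term has norm $\lesssim2^{j\kappa}$ from $L^{q/p}$ to $L^q$, for $q_0\le q\le\infty$. For $j\ge1$, interpolation between $q=\infty$ and Lemma \ref{piece} improves this to $2^{j(\kappa-(n+1)/q)}$, which is summable for $q\le q_1$.

By scaling, the operator with kernel $\chi_+^{-\zeta}(Q)$ has norm $\lesssim(\tau-\tau')^{n-2\kappa-n(p-1)/q}$. By \eqref{kappa}, this exponent is at least $2n/q_0-2\kappa>-2(1-\mu)/q_0$. The lemma now follows from \eqref{Wker}, $\kappa\ge k$ and $\tau-\tau'\ge(1-\mu)(t-t')^{1/(1-\mu)}$.
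\end{proof}

From now on $q=q_1$. Write $x=r\omega$, $y=r'\omega'$, $s=\tau+2M-r$ and $s'=\tau'+2M-r'$. All functions considered are supported in $\{s\ge M\}$. For dyadic numbers $T\in\{2M,4M,\dots\}$ and $S\in\{M,2M,4M,\dots,T\}$ let
\[
D_{T,S}=\{(t,x):t>0,\ T\le\tau+2M<2T,\ S\le s<2S\}.
\]
Its Lebesgue measure is $|D_{T,S}|\sim T^{n-\mu}S$. Let $\bar L^q(D)$ denote the $L^q$ space of the probability measure $\md t\,\md x/|D|$, and define
\[
X_{T,S}(w)=T^kS^{1/p}\|w\|_{\bar L^q(D_{T,S})},\qquad Y_{T,S}(F)=T^{kp}S\|F\|_{\bar L^{q/p}(D_{T,S})}.
\]
By H\"older's inequality and \eqref{ids},
\begin{equation}\label{holder}
Y_{T,S}(|w_1|^{p-1}w_2)\le X_{T,S}(w_1)^{p-1}X_{T,S}(w_2),\qquad\|F\|_{L^1(D_{T,S})}\lesssim T^\ell Y_{T,S}(F).
\end{equation}
The main linear estimate is the following.

\begin{lemma}\label{dyadic}
There is $\delta>0$ such that
\[
X_{T,S}(\cW F)\le C\sum_{T'\le T}\min\Big(\frac{T'}S,\frac S{T'}\Big)^\delta\sum_{S'\le\min(S,T')}Y_{T',S'}(F).
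\]
\end{lemma}

\begin{proof}
Let $D=D_{T,S}$, and let $F$ be supported in $D'=D_{T',S'}$. By finite propagation speed we may assume $T'\le T$ and $S'\le S$. For $T=2M$ the estimate follows from Lemma \ref{fixed} and Young's inequality in $t$. So let $T\ge4M$, which gives $\tau\sim T$ on $D$.

Put $e(b)=d(1-(p-1)/b)$. For a kernel $N$ on $D\times D'$, let $\|N\|_b$ be the norm of the operator
\[
F\mapsto|D'|^{-1}\iint_{D'}NF\,\md t'\,\md y,\qquad \bar L^{b/p}(D')\to\bar L^b(D).
\]
We claim that
\begin{equation}\label{goal}
\|N\|_q\lesssim\min(1,S/T')^{e(q)}\qquad\text{for } N=(TS)^\kappa1_{t'<t}\,\chi_+^{-\zeta}(Q).
\end{equation}
The factor $(\tau\tau')^{\zeta-k}$ in \eqref{Wker} is a product of functions of $t$ and $t'$, and is $O((TT')^{\kappa-k})$. Also
\[
T^kS^{1/p}\cdot(TT')^{\kappa-k}(TS)^{-\kappa}|D'|\cdot T'^{-kp}S'^{-1}\sim(T'/S)^{\kappa-1/p}.
\]
By \eqref{kappa}, $0<\kappa-1/p\le e(q_0)<e(q)$. So \eqref{goal} implies the lemma. We prove it in three cases.

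\medskip
\textbf{Case I. $T'\le S/16$.}
Here $\tau-\tau'-|x-y|\ge S-4T'\ge S/2$ and $\tau-\tau'\ge T/2$. Thus $Q\ge TS/4$ and $|N|\lesssim1$, which gives \eqref{goal}.

\medskip
In the other two cases $T'\ge S/8$. We shall split $N=\sum_{j\ge0}N_j$, in the sense of distributions, so that
\begin{align}
|N_j|&\lesssim2^{j\kappa}1_{Q\ge-CTS}&&(j\ge0),\label{size}\\
\|N_j\|_{q_0}&\lesssim2^{j(\kappa-(n+1)/q_0)}(S/T')^{e(q_0)}&&(j\ge1).\label{osc}
\end{align}
To see that this suffices, use the identity
\begin{equation}\label{Q}
Q=(s-s')(\tau-\tau'+r-r')-rr'|\omega-\omega'|^2.
\end{equation}
If $T'\ge4S$, then $rr'\ge TT'/4$, so $|\omega-\omega'|^2\le CS/T'$ on the support of $N_j$. If $T'<4S$ this is trivially true. Young's inequality on $\Sp$ now gives $\|N_j\|_b\lesssim2^{j\kappa}(S/T')^{e(b)}$ for $q_0\le b\le\infty$. For $j=0$ we take $b=q$. For $j\ge1$ we interpolate between $b=\infty$ and \eqref{osc}, and get $\|N_j\|_q\lesssim2^{j(\kappa-(n+1)/q)}(S/T')^{e(q)}$. Summing in $j$ gives \eqref{goal}.

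In terms of the unnormalized measures, \eqref{osc} says that the integral operator with kernel $N_j$ satisfies
\begin{equation}\label{osc2}
\|N_j\|_{L^{q_0'}(D')\to L^{q_0}(D)}\lesssim2^{j\kappa}\big(2^{-j(n+1)}\,T^{n-\mu}T'^{1-\mu}S^nS'\big)^{1/q_0}.
\end{equation}

\textbf{Case II. $T'\ge S/8$ and $S'\ge S/16$.}
Let $N_j=(TS)^{\kappa-\zeta}1_{t'<t}\,\Theta_j(Q/(TS))$. Then \eqref{size} holds. Consider the kernel $1_{t'<t}(\tau-\tau')^{-2/q_0}$ between the time intervals of $D'$ and $D$. Its $L^{q_0'}\to L^{q_0}$ norm is $\lesssim(T^{-2}(TT')^{1-\mu})^{1/q_0}$. For $T'\le T/4$ this is H\"older's inequality, since $\tau-\tau'\sim T$. For $T'\ge T/2$ it is the Hardy--Littlewood--Sobolev inequality, since $\tau-\tau'\gtrsim T^\mu(t-t')$ by convexity of $\phi$. Combining this with Lemma \ref{piece} for $P=TS$ gives \eqref{osc2}.

\medskip
\textbf{Case III. $T'\ge S/8$ and $S'\le S/32$.}
We slice $D'$ by the cones $s'=\text{const}$. On $D'$ we have $r'\sim\tau'\sim T'$. Fix $s'$, and use hyperbolic polar coordinates centered at the vertex of this cone:
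\[
(\tau+2M-s',x)=\varrho\,\xi,\qquad\xi\in\mathbb H^n.
\]
On $D$ we have $\varrho^2=(s-s')(s-s'+2r)\sim TS$, and
\[
Q=\varrho^2(1-e^z),\qquad\text{where } e^z=2r'[\xi,\omega']/\varrho.
\]
If $t'\ge t$, then $|x-y|\ge r'-r>\tau'-\tau$, so $Q<0$. The factor $1_{t'<t}$ can therefore be dropped. Put
\[
\Psi(z)=e^{dz}\chi_+^{-\zeta}(1-e^z),\qquad\Psi_j=\Psi*\beta_j,\qquad N_j=(TS)^\kappa\varrho^{-2\zeta}e^{-dz}\Psi_j(z).
\]
The beta integral and Stirling's formula give
\[
\hat\Psi(\lambda)=\frac{\Gamma(d-i\lambda)}{\Gamma(d+1-\zeta-i\lambda)},\qquad|\hat\Psi(\lambda)|\lesssim\langle\lambda\rangle^{\kappa-1}.
\]
Hence $|\Psi_j|\lesssim2^{j\kappa}$. Directly from the definition, $\Psi_j=0$ for $z\ge1$ and $|\Psi_j|\lesssim e^{dz}$ for $z\le-2$. This proves \eqref{size}.

Let $j\ge1$. Since $|\Gamma(i\lambda)/\Gamma(d+i\lambda)|\sim|\lambda|^{-1}\langle\lambda\rangle^{1-d}$, \eqref{beta} gives
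\[
\Big|\hat\Psi_j(\lambda)\frac{\Gamma(i\lambda)}{\Gamma(d+i\lambda)}\Big|\lesssim2^{j(\kappa-d-1)}.
\]
Write $e^{-dz}\Psi_j(z)=\frac1{2\pi}\int\hat\Psi_j(\lambda)(2r'[\xi,\omega']/\varrho)^{-d+i\lambda}\md\lambda$. For fixed $\varrho$, Lemma \ref{helg} and Plancherel's theorem in $\log r'$ yield
\[
\Big\|\iint e^{-dz}\Psi_j(z)\varphi(r',\omega')\frac{\md r'}{r'}\md\omega'\Big\|_{L^2(\mathbb H^n)}\lesssim2^{j(\kappa-d-1)}\big\|(\varrho/r')^d\varphi\big\|_{L^2(\frac{\md r'}{r'}\md\omega')}.
\]
We have $\md t\,\md x\sim T^{-\mu}\varrho^n\md\varrho\,\md\xi$ on $D$, and $\md t'\,\md y\sim T'^{n-\mu}\frac{\md r'}{r'}\md\omega'\,\md s'$ on $D'$. Take the $L^2$ norm in $\varrho$, and then integrate in $s'$ by the Minkowski and Cauchy--Schwarz inequalities. The result is
\begin{align*}
\|N_j\|_{L^2(D')\to L^2(D)}^2&\lesssim4^{j(\kappa-d-1)}\Big(\frac{TS}{T'^2}\Big)^d\cdot T^{-\mu}(TS)^{d+1}\cdot T'^{n-\mu}S'\\
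&=4^{j\kappa}\,2^{-j(n+1)}\,T^{n-\mu}T'^{1-\mu}S^nS'.
\end{align*}
Interpolation with the $L^1\to L^\infty$ bound from \eqref{size} gives \eqref{osc2}.
\end{proof}

For $T\ge4S$, the coordinates $((\tau+2M)/T,s/S,\omega)$ identify $D_{T,S}$ with $\mathcal B=[1,2)^2\times\Sp$. Let $\langle w\rangle_{T,S}$ denote $(\tau+2M)^kS^{1/p}w$, regarded as a function on $\mathcal B$. Then $X_{T,S}(w)\sim\|\langle w\rangle_{T,S}\|_{L^q(\mathcal B)}$.

\begin{lemma}\label{compact}
Fix $L\in\{2,4,8,\dots\}$. Consider all $T\ge4LS$ and all $F$ supported in $\{S/L\le\tau+2M<LS\}$ with $\sum_{T',S'}Y_{T',S'}(F)\le1$. The functions $\langle\cW F\rangle_{T,S}$ form a precompact subset of $L^q(\mathcal B)$.
\end{lemma}

\begin{proof}
In the preceding proof, discard the terms with $j>j_0$ or $|\operatorname{Im}\zeta|>j_0$. The error in $L^q(\mathcal B)$ tends to $0$ uniformly as $j_0\to\infty$. By \eqref{Q}, the function $Q/(TS)$ is bounded and Lipschitz on $\mathcal B$, uniformly in $T$, $S$ and the source point. The same holds for $\tau/T$, and for $\varrho^2/(TS)$ in Case III. Furthermore $\Theta_j$ is Lipschitz, and
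\[
e^{-dz}\Psi_j(z)=\int e^{-dz'}\chi_+^{-\zeta}(1-e^ze^{-z'})\beta_j(z')\,\md z'
\]
is a Lipschitz function of $e^z=1-Q/\varrho^2\in[0,\infty)$. So the remaining part of the kernel of $\cW$, multiplied by $(TS)^k$, is uniformly bounded and Lipschitz on $\mathcal B$. By \eqref{holder}, $\|F\|_{L^1}\le C_LS^{k-1/p}$. The Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

The proof has five steps.

\medskip
\textbf{Step 1. The free solution}

\begin{lemma}\label{free}
We have $|u_0|\le C(\tau+2M)^{-k}s^{-k}$, and $\tau^ku_0(t,(\tau-z)\omega)\to\cF(z,\omega)$ as $t\to\infty$. The function $A_0$ is Lipschitz and not identically zero.
\end{lemma}

\begin{proof}
For $x=(\tau-z)\omega$,
\begin{equation}\label{expand}
\tau^2-|x-y|^2=2\tau\Big(z+\omega\cdot y-\frac{|y+z\omega|^2}{2\tau}\Big).
\end{equation}
For bounded $y,z$, the last bracket converges in $C^\infty$ to $z+\omega\cdot y$, whose gradient in $y$ does not vanish. So \eqref{u0} gives the limit, locally uniformly, and also the bound for $z\le2M$. For $z\ge2M$ and $|y|\le M$ we have $\tau^2-|x-y|^2\ge\tau z/2$, and the bound again follows from \eqref{u0}.

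The map $(f,g)\mapsto\cF$ commutes with rotations, so $|\cF|+|\nabla_\omega\cF|\le C\langle z\rangle^{-k}$. Since $kp>1$, $A_0$ is finite and Lipschitz.

Suppose that $\cF\equiv0$. The Laplace transform of \eqref{rad} in $z$ gives
\[
\int e^{\lambda\omega\cdot y}\big(c_1(\lambda/2)^{1-\mu}f+c_2g\big)\md y=0
\]
for $\lambda>0$, hence for $\operatorname{Re}\lambda\ge0$. Use this at $(i\xi,\omega)$ and at $(-i\xi,-\omega)$ with $\xi>0$. Since $i^{1-\mu}\ne(-i)^{1-\mu}$, we get $\hat f=\hat g=0$, contrary to the assumption.
\end{proof}

\textbf{Step 2. The limit equation}

\medskip
By \eqref{Rprop}, $0<K(a)\le Ca^{-\ell}$. Since $\ell<d$, the operator $\cK$ is bounded on $C(\Sp)$. So \eqref{ode} is well posed, and $0<\sigma_*<\infty$ by Remark \ref{explicit} and Lemma \ref{free}. Put $U=\cK A$. Then $U>0$ and $\partial_\sigma U=\cK(U^p)$.

\begin{lemma}\label{harnack}
We have $\max U(\sigma)\le C\min U(\sigma)$ for $0\le\sigma<\sigma_*$. Consequently $\int_0^{\sigma_*}\|A(\sigma)\|_{L^1}^p\md\sigma=\infty$.
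\end{lemma}

\begin{proof}
Let $\alpha=(n-1)/(p+1)$ and $K_c(a)=c^{-\alpha}K(a/c)$. Then $K_c$ is given by \eqref{K} with $R(z/2)$ replaced by $c^{d-1/p-\alpha}R(z/(2c))$. By \eqref{ids}, $\alpha\ge\ell$, that is, $d-1/p-\alpha\le-\mu/2$. So \eqref{Rprop} shows that
\begin{equation}\label{Kmon}
\begin{gathered}
K_c(a)\ \text{is nonincreasing in $c$ and in $a$},\\
K_1(a)-K_c(a)\ \text{is nonincreasing in $a$ for $c\ge1$}.
\end{gathered}
\end{equation}

For $b\in\R^n$ with $|b|>1$, define
\[
J(\omega)=\frac{|\omega-b|^2}{|b|^2-1},\qquad\omega^*=b+\frac{\omega-b}{J(\omega)},\qquad U^*(\omega)=J(\omega)^{-\alpha}U(\omega^*).
\]
The inversion $\omega\mapsto\omega^*$ preserves $\Sp$. It exchanges $\Sigma=\{J>1\}$ with $\{J<1\}$, and $\md\omega^*=J^{1-n}\md\omega$. For $\omega,\eta\in\Sigma$ write $c=J(\omega)$, $c'=J(\eta)$ and $a=1-\omega\cdot\eta$. Direct computation gives $1-\omega^*\cdot\eta^*=a/(cc')$ and
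\[
c(1-\omega^*\cdot\eta)=c'(1-\omega\cdot\eta^*)=\tilde a:=a+\tfrac12(|b|^2-1)(c-1)(c'-1)\ge a.
\]
Since $\alpha p+1-n=-\alpha$, for $\omega\in\Sigma$ we obtain
\begin{align*}
\partial_\sigma(U-U^*)(\omega)={}&\int_\Sigma\big[K_1(a)-K_c(\tilde a)\big]\big(U^p-(U^*)^p\big)\md\eta\\
&+\int_\Sigma\big[K_1(a)-K_{cc'}(a)-K_c(\tilde a)+K_{c'}(\tilde a)\big](U^*)^p\,\md\eta.
\end{align*}
By \eqref{Kmon}, the first bracket lies in $[0,K(a)]$. The second is nonnegative, because
\[
K_1(a)-K_{cc'}(a)\ge K_1(\tilde a)-K_{cc'}(\tilde a)\ge K_c(\tilde a)-K_{c'}(\tilde a).
\]
Gronwall's inequality for $\sup_\Sigma(U^*-U)_+$ now shows that the inequality $U^*\le U$ on $\Sigma$ persists if it holds at $\sigma=0$.

The function $\log U(0,\cdot)$ has a Lipschitz constant $L_0$, because $A_0$ is Lipschitz and $\cK$ commutes with rotations. So the inequality holds at $\sigma=0$ if $L_0|\omega^*-\omega|\le\alpha\log J$ on $\Sigma$. This is clear where $J\ge e^{2L_0/\alpha}$. Elsewhere on $\Sigma$,
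\[
|\omega^*-\omega|=\sqrt{J(|b|^2-1)}\,(1-1/J)\le e^{L_0/\alpha}\sqrt{|b|^2-1}\,\log J.
\]
Hence there is $\delta_1>0$ such that $U^*\le U$ on $[0,\sigma_*)\times\Sigma$ whenever $1<|b|\le1+2\delta_1$.

Given $\omega_1\ne\omega_2$, take $b=\omega_2+\delta_1(\omega_2-\omega_1)$. Then $\omega_1^*=\omega_2$ and $J(\omega_1)=1+1/\delta_1$. Therefore $U(\sigma,\omega_2)\le(1+1/\delta_1)^\alpha U(\sigma,\omega_1)$, which is the first assertion. It implies $\partial_\sigma A=U^p\le C\|A\|_{L^1}^p$. Since $\|A\|_{L^\infty}$ is unbounded on $[0,\sigma_*)$, the second assertion follows.
\end{proof}

\textbf{Step 3. An approximate solution}

\medskip
Fix $\sigma_1\in(\sigma_*/2,\sigma_*)$ and put $h=\ve^{p(p-1)}$. In Steps 3 and 4 constants may depend on $\sigma_1$. Let $T_1$ be the largest dyadic number with $h\log T_1\le\sigma_1$. For small $\ve$, on the region $\{\tau+2M<2T_1,\ s\ge M\}$, define
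\[
V=(\tau+2M)^{-k}s^{-1/p}\,U(h\log s,\omega),\qquad G=|u_0|^p+hV^p.
\]
For $S\le T\le T_1$ we have $X_{T,S}(u_0)\le CS^{-\ell}$ and $X_{T,S}(V)\le C$. There are $O(1/h)$ dyadic numbers up to $T_1$, so
\begin{equation}\label{Gsum}
\sum_{S\le T}Y_{T,S}(G)\le C.
\end{equation}

The source $G$ concentrates on the light cone. To make this precise, let $\ve\to0$, $S\to\infty$ and $h\log S\to\sigma$, and keep $\tau'/S$ in a fixed compact subinterval of $(0,\infty)$. Then, in the variables $(\bar\tau,\bar y)=(\tau',y)/S$, we have the weak convergence of measures
\begin{equation}\label{weak}
S^{-\ell}G\,\md t'\,\md y\ \rightharpoonup\ (1-\mu)^\mu\,\bar\tau^{\ell-1}A(\sigma,\omega')\,\md\bar\tau\,\md\omega'\quad\text{on the cone }\{\bar y=\bar\tau\omega'\}.
\end{equation}
Indeed, for each fixed $\eta>0$ the part $s'\ge\eta S$ has mass $o(1)$. On the rest, $r'=\tau'+O(\eta S)$. By Lemma \ref{free}, dominated convergence and \eqref{ode},
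\[
\int_M^{\eta S}\tau'^{kp}G\,\md s'\to A_0(\omega')+\int_0^\sigma U(\sigma',\omega')^p\,\md\sigma'=A(\sigma,\omega').
\]
Since $n-1-\mu-kp=\ell-1$, letting $\eta\to0$ gives \eqref{weak}.

\begin{lemma}\label{approx}
There is $B_0$, independent of $\ve$, with $X_{T,S}(\cW G)\le B_0$ for $S\le T\le T_1$. Moreover,
\[
\max_{T\le T_1}\ h\sum_{S\le T}X_{T,S}(\cW G-V)\to0\qquad\text{as }\ve\to0.
\]
\end{lemma}

\begin{proof}
The first statement follows from Lemma \ref{dyadic} and \eqref{Gsum}. In the second, the terms with $S\le1/h$ or $T/S\le1/h$ contribute $O(h\log(1/h))$. So it suffices to show that $X_{T,S}(\cW G-V)\to0$ along any sequence with $\ve\to0$, $S\to\infty$, $T/S\to\infty$ and $h\log S\to\sigma$. Write $\bar s=s/S$. Along such a sequence, $\langle V\rangle_{T,S}\to\bar s^{-1/p}U(\sigma,\omega)$ uniformly.

Let $G^L$ be the restriction of $G$ to $\{S/L\le\tau'+2M<LS\}$. By Lemma \ref{dyadic} and \eqref{Gsum},
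\begin{equation}\label{tail}
X_{T,S}\big(\cW(G-G^L)\big)\le CL^{-\delta}.
\end{equation}
Fix $L$. As in \eqref{expand},
\[
\frac Q{4\tau\tau'}-\frac{\bar s-\bar\tau+\omega\cdot\bar y}{2\bar\tau}\to0\quad\text{in }C^\infty(\mathcal B),
\]
uniformly on the support of $G^L$. The second fraction has a nonvanishing derivative in $\bar s$. So we can pair \eqref{Wker} with a test function on $\mathcal B$ and pass to the limit using \eqref{weak}. With $a=1-\omega\cdot\omega'$, we find that $\langle\cW G^L\rangle_{T,S}$ converges in distributions to
\[
w^L=c_0(1-\mu)^\mu\int\!\!\int_{\Sp}\!\int_{1/L}^L2^\zeta\,\bar\tau^{\zeta-1-1/p}\chi_+^{-\zeta}(\bar s-a\bar\tau)A(\sigma,\omega')\,\md\bar\tau\,\md\omega'\,\md\fm(\zeta).
\]
By Lemma \ref{compact} the convergence holds in $L^q(\mathcal B)$. By \eqref{tail}, $w^L$ has a limit $w$ in $L^q(\mathcal B)$ as $L\to\infty$, and $\langle\cW G\rangle_{T,S}\to w$ in $L^q(\mathcal B)$.

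It remains to compute $w$. After pairing with a test function of $\bar s$, the factor $\chi_+^{-\zeta}(\bar s-a\bar\tau)$ is bounded and vanishes for $a\bar\tau\ge2$. So the inner integral is dominated by $a^{1/p-\kappa}$. This is integrable on $\Sp$, because $\kappa-1/p<d$ by \eqref{kappa}. We may therefore integrate over all $\bar\tau>0$. The identity $\chi_+^{b}*\chi_+^{b'}=\chi_+^{b+b'+1}$ and the beta integral give
\begin{align*}
\int_0^\infty2^\zeta\bar\tau^{\zeta-1-1/p}\chi_+^{-\zeta}(\bar s-a\bar\tau)\,\md\bar\tau&=\frac{2^\zeta\,\Gamma(\zeta-1/p)}{\Gamma(1/p')}\,a^{1/p-\zeta}\,\bar s^{-1/p}\\
&=\frac{2^d\,\Gamma(d+1/p')}{\Gamma(1/p')}\,\bar s^{-1/p}\int_0^\infty\frac{\chi_+^{d-\zeta}(z/2)}{(z+a)^{d+1/p'}}\,\md z.
\end{align*}
Integration against $\fm$ turns $\chi_+^{d-\zeta}$ into $R$. By \eqref{K}, $w=\bar s^{-1/p}\cK A(\sigma,\omega)=\bar s^{-1/p}U(\sigma,\omega)$, as required.
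\end{proof}

\textbf{Step 4. The lower bound of $T_\ve$}

\medskip
Write $u=\ve u_0+\ve^pv$. Then $v=\cW F$, where $F=\ve^{-p}|u|^p=|u_0+\ve^{p-1}v|^p$. Define $t_1$ by $\phi(t_1)+2M=2T_1$. Suppose that $t_0\le t_1$, $t_0<T^{(q)}$, and
\begin{equation}\label{boot}
X_{T,S}(1_{t<t_0}v)\le B_0+1\qquad\text{for all }S\le T\le T_1.
\end{equation}
In the following estimates all functions are restricted to $t<t_0$. Lemma \ref{dyadic} remains valid for such restrictions, since $\cW F(t)$ depends only on earlier times. The terms $o(1)$ tend to zero with $\ve$, uniformly in $T$, $S$ and $t_0$.

For real $a,b$ we have $\big||a+b|^p-|a|^p-|b|^p\big|\le C(|a|^{p-1}|b|+|a||b|^{p-1})$. Therefore
\[
|F-G|\le C\Big(\ve^{p-1}|u_0|^{p-1}|v|+\ve^{(p-1)^2}|u_0||v|^{p-1}+h(|v|+V)^{p-1}|v-V|\Big).
\]
Put $e_S=\max_{S\le T\le T_1}X_{T,S}(v-\cW G)$. By \eqref{holder} and \eqref{boot},
\[
Y_{T,S}(F-G)\le C\Big(\ve^{p-1}S^{-\ell(p-1)}+\ve^{(p-1)^2}S^{-\ell}+he_S+hX_{T,S}(\cW G-V)\Big).
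\]
Summing and using Lemma \ref{approx}, we get for all $S,T'\le T_1$
\begin{equation}\label{FG}
\sum_{S'\le\min(S,T')}Y_{T',S'}(F-G)\le o(1)+Ch\sum_{S'\le S}e_{S'}.
\end{equation}
Lemma \ref{dyadic} now gives $e_S\le o(1)+Ch\sum_{S'\le S}e_{S'}$. There are $O(1/h)$ values of $S$, so the discrete Gronwall inequality yields $\max_Se_S=o(1)$.

Thus for small $\ve$ the bound \eqref{boot} improves to $B_0+\frac12$. Its left side is continuous in $t_0$ and vanishes at $t_0=0$. By continuity and \eqref{cont}, $T_\ve\ge T^{(q)}>t_1$, and the above estimates hold with $t_0=t_1$. Since $h\log T_1\to\sigma_1$ and $\sigma_1<\sigma_*$ is arbitrary,
\begin{equation}\label{lower}
\liminf_{\ve\to0}h\log\phi(T_\ve)\ge\sigma_*.
\end{equation}

\textbf{Step 5. The upper bound of $T_\ve$}

\medskip
By Step 4, the right side of \eqref{FG} is $o(1)$. With \eqref{holder} and \eqref{weak}, this gives
\[
\ve^{-p}T^{-\ell}\iint_{T\le\tau+2M<2T}|u|^p\,\md x\,\md t=(1-\mu)^\mu\,\frac{2^\ell-1}\ell\,\|A(h\log T)\|_{L^1}+o(1),
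\]
uniformly for $\sigma_*/4\le h\log T\le\sigma_1$. Take $\rho_0=e^{\sigma_*/(2h)}$ and $\rho_1=T_1$. Given $\rho\in[\rho_0,\rho_1]$, use the dyadic $T$ with $2T\le\rho<4T$. Since $\|A\|_{L^1}\ge\|A_0\|_{L^1}>0$, for all small $\ve$ we obtain
\[
\rho^{-\ell}I(\rho)\ge c\,\ve^p\|A(h\log\rho)\|_{L^1},\qquad\rho_0\le\rho\le\rho_1,
\]
where $c>0$ does not depend on $\sigma_1$. In particular $I(\rho_0)\ge C_0\ve$ for small $\ve$. As $\ve^{p^2}/h=\ve^p$, we also have
\[
H(\rho_1)\ge c^p\ve^p\int_{\sigma_*/2}^{h\log T_1}\|A(\sigma)\|_{L^1}^p\,\md\sigma.
\]
Lemma \ref{criterion} now gives
\[
\limsup_{\ve\to0}h\log\phi(T_\ve)\le\sigma_1+C_0\Big(c^p\int_{\sigma_*/2}^{\sigma_1}\|A(\sigma)\|_{L^1}^p\,\md\sigma\Big)^{1-p}.
\]
By Lemma \ref{harnack}, the right side tends to $\sigma_*$ as $\sigma_1\to\sigma_*$. Together with \eqref{lower}, this shows that $h\log\phi(T_\ve)\to\sigma_*$. Since $\log\phi(T_\ve)=\frac{m+2}2\log T_\ve+O(1)$, Theorem \ref{thm2} follows. \qed

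\end{document}
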